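\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{prop}{Proposition}[subsection]
\newtheorem{lem}[prop]{Lemma}
\newtheorem{thm}[prop]{Theorem}
\newtheorem{thm0}{Theorem}[section]
\theoremstyle{definition}
\newtheorem{definit}[prop]{Definition}
\setlist[enumerate]{label=(\roman*)}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Zp}{\Z_p}
\newcommand{\Qp}{\Q_p}
\newcommand{\bD}{\mathbb D}
\newcommand{\bF}{\mathbb F}
\newcommand{\bW}{\mathbb W}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cL}{\mathcal L}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\ff}{\mathfrak f}
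\newcommand{\fg}{\mathfrak g}
\newcommand{\ft}{\mathfrak t}
\newcommand{\fX}{\mathfrak X}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\Fil}{\mathrm{Fil}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\Ad}{\mathrm{Ad}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\cris}{\mathrm{cris}}
\newcommand{\rig}{\mathrm{rig}}
\newcommand{\unr}{\mathrm{unr}}
\newcommand{\ks}{\mathrm{ks}}
\newcommand{\rhobar}{\overline\rho}

\title{The infinite fern for reductive groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $p$ be a prime number and $G$ a split reductive group of any type. We show that if a smooth connected rigid analytic family of $G$-valued representations of $\Gal(\overline\Q_p/\Qp)$ is transverse to the crystalline locus at one nondegenerate crystalline point, then its crystalline points are Zariski dense. We deduce that, over a totally real field in which $p$ splits completely, the geometric points are Zariski dense in every component of an odd Galois deformation space which contains a nondegenerate point satisfying the expected vanishing of adjoint cohomology. Such density theorems were known for $\GL_2$ and for unitary groups, by means of eigenvarieties. Our proof uses no automorphic forms and applies to the exceptional groups.
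\end{abstract}

\tableofcontents

\section{Introduction}\label{sec:intro}

Let $p$ be a prime number and $E$ a finite extension of $\Qp$, with ring of integers $\cO$ and residue field $\bF$. Let $F$ be a totally real field, $S$ a finite set of places containing those above $p$ and $\infty$, and $\Gal_{F,S}$ the Galois group of the maximal extension of $F$ unramified outside $S$. Let $\cG$ be a smooth affine group scheme over $\cO$ whose neutral component $G$ is split reductive. The lifts of a continuous homomorphism $\rhobar:\Gal_{F,S}\to\cG(\bF)$ are parametrized by a rigid analytic space $\fX$, the generic fibre of the framed deformation ring. The points of $\fX$ which are crystalline above $p$ are geometric in the sense of Fontaine and Mazur. For given Hodge--Tate weights, the irreducible ones are expected to be isolated up to conjugation. As the weights vary, are there enough of them to be Zariski dense?\bigskip

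The question goes back to Gouv\^ea and Mazur \cite{GM98}, who answered it for unobstructed modular representations in $\GL_2$. Their argument is the \emph{infinite fern}: a modular form has two refinements, each lies on a family of modular forms, the forms in these families again have two refinements, and so on. Density theorems were then obtained by B\"ockle for $\GL_2$ \cite{Bo01}, by Chenevier for Hilbert modular forms and unitary groups in three variables \cite{Ch11} (see also \cite{Al19}), and by Hellmann--Margerin--Schraen \cite{HMS22} and Hernandez--Schraen \cite{HS22} for unitary groups of any rank. All these results concern groups of type $A$, and the families come from eigenvarieties.\bigskip

For a general $\cG$, for instance of type $E_8$, one does not know how to attach Galois representations to automorphic forms. Galois cohomology can still produce a family through a \emph{non-critical} refinement. But at the new crystalline points of this family the other refinements may be critical, and one cannot perturb the Hodge filtration to avoid this, as one does in local deformation spaces \cite{Ch13}. This is the difficulty which confines \cite{Ch11} to three variables (see the introduction of \cite{HS22}). It is overcome in \cite{HMS22} and \cite{HS22} by using eigenvarieties at critical points. In this paper we construct a fern for any $\cG$ with neither eigenvarieties nor critical refinements.\bigskip

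Fix a split maximal torus and a Borel subgroup $T\subset B=TN$ of $G$, and let $\Delta\subset\Phi^+\subset\Phi$ be the simple roots, the roots of $B$ and the roots of $G$. Write $\fg,\fb,\ft$ for the Lie algebras of $G,B,T$ over $E$. For $n\in N(E)$ and $\alpha\in\Delta$ let $n_\alpha\in E$ be the $\alpha$-coordinate of the image of $n$ in $N/[N,N]$. For $\lambda\in X_*(T)$ and a representation $V$ of $T$ put $\Fil_\lambda^iV:=\bigoplus_{\chi(\lambda)\le -i}V_\chi$, where $\chi(\lambda):=\langle\chi,\lambda\rangle$. Put $\Gal_p:=\Gal(\overline\Q_p/\Qp)$.

We call $r:\Gal_p\to G(E)$ \emph{nondegenerate} if it is crystalline and if the tensor functor $V\mapsto D_\cris(V\circ r)$ on representations of $G$ is isomorphic to
\begin{equation}\label{eq:triple}
V\longmapsto\big(V,\ \phi,\ n\Fil^\bullet_\lambda V\big)
\end{equation}
for some $\lambda\in X_*(T)$, $\phi\in T(E)$ and $n\in N(E)$ such that
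\begin{equation}\label{eq:dominant}
\alpha(\lambda)>0\ \ \forall\,\alpha\in\Delta,\qquad \alpha(\phi)\notin\{1,p\}\ \ \forall\,\alpha\in\Phi,
\end{equation}
and $n_\alpha\ne0$ for all $\alpha\in\Delta$. For $\GL_d$ the condition on the filtration says that one refinement and its $d-1$ neighbours are non-critical. Nothing is asked of the other refinements. Our main result is:

\begin{thm0}[Theorem \ref{thm:global}]\label{thm:globalintro}
Assume that $p$ splits completely in $F$. Let $x\in\fX(E)$, and let $\Gal_{F,S}$ act on $\fg$ through the corresponding lift $\rho_x$. Assume:
\begin{enumerate}
\item $\rho_x$ is odd, that is, $\dim_EH^0(F_v,\fg)=\dim N$ for $v\mid\infty$;
\item $H^1_f(F,\fg)=0$, and $H^2(F_v,\fg)=0$ for the finite $v\in S$ prime to $p$;
\item for $v\mid p$ the restriction of $\rho_x$ to $\Gal(\overline F_v/F_v)$ has values in $G(E)$ and is nondegenerate.
\end{enumerate}
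Then $\fX$ is smooth at $x$ of dimension $\dim G+[F:\Q]\dim B$, and the points which are crystalline at all $v\mid p$ are Zariski dense in the irreducible component of $\fX$ through $x$.
\end{thm0}

When $\rhobar$ is unobstructed this component is the whole of $\fX$. We make no claim about components without such a point $x$, nor about the automorphy of the points we construct. Condition (ii) is predicted, for pure $\rho_x$, by the Bloch--Kato conjecture. For large $p$, a general source of odd geometric lifts is the method of Fakhruddin--Khare--Patrikis \cite{FKP21}, which Nikoloski \cite{Ni24} has refined so that the adjoint Selmer group vanishes. Another source is the principal $\SL_2$, which Patrikis \cite{Pa16} used to construct representations with exceptional monodromy. Together with the theorems of Newton and Thorne, it gives a statement with no hypothesis on $p$ and no auxiliary ramification:

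\begin{thm0}[Theorem \ref{thm:levelone}]\label{thm:leveloneintro}
Let $G$ be a split adjoint group whose Weyl group contains $-1$, for instance of type $G_2$, $F_4$, $E_7$ or $E_8$. For every prime $p$ there are $E$, a homomorphism $\rhobar:\Gal_{\Q,\{p,\infty\}}\to G(\bF)$ and an irreducible component of $\fX$ of dimension $\dim G+\dim B$ in which the points crystalline at $p$ are Zariski dense.
\end{thm0}

For $E_8$ this component has $128$ parameters modulo conjugation.\bigskip

Both theorems follow from a local statement. Let $X$ be a rigid space over $E$ and $\rho:\Gal_p\to G(\cO(X))$ a continuous homomorphism. For $y\in X(E)$, differentiating $\rho$ gives a linear map $\ks:T_yX\to H^1(\Qp,\fg)$. We say that $X$ is \emph{transverse} at a crystalline point $y$ if $\ks$ induces a surjection onto $H^1(\Qp,\fg)/H^1_f(\Qp,\fg)$.

\begin{thm0}[Theorem \ref{thm:local}]\label{thm:localintro}
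Let $X$ be a closed polydisc. If $X$ is transverse at one nondegenerate point, then the nondegenerate points of $X(E)$ at which $X$ is transverse are Zariski dense in $X$.
\end{thm0}

Let us describe the proof of Theorem \ref{thm:localintro}. A transverse point with a refinement as in (\ref{eq:triple}) is called a \emph{good pair}. Each good pair lies on a smooth family of trianguline representations, its \emph{leaf}, in which good pairs are Zariski dense (Proposition \ref{prop:leaf}). For $\alpha\in\Delta$ a good pair also has a \emph{twin}, obtained by applying the reflection $s_\alpha$ to the refinement. The twin is non-critical but need not be good. There are two steps.
\begin{enumerate}
\item Every leaf contains a good pair whose twin is good (Proposition \ref{prop:walk}). We freeze the weight $\alpha(\lambda)$ at a large integer $k$ and let the other weights move. The extension classes of the twin then vary analytically. To see that they are not identically zero, we evaluate them at points of \emph{non-dominant} weight. There the classes of the two refinements are two projections of one dual exponential. (This is the local mechanism by which the two $p$-adic $L$-functions of a modular form interpolate the same critical values, compare \cite{PR94}.)
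\item If a function vanishes at all good pairs, so does its differential (Proposition \ref{prop:df}). As in \cite{Ch11} this is a question about tangent spaces. However we do not try to span the tangent space at one point by leaves. We filter it by the height of roots, and we argue by induction on the height at all good pairs simultaneously. A suitable twin lowers the height of a given root, and by (i) we can move to a point where this twin is good.
\end{enumerate}

We finish with some notation. For an affinoid $E$-algebra $A$ let $\cR_A$ be the Robba ring of $\Qp$ with coefficients in $A$, and $\cR_A(\delta)$ the $(\varphi,\Gamma)$-module of rank one attached to a continuous character $\delta:\Qp^\times\to A^\times$. We write $z$ for the character $a\mapsto a$, $z^\lambda$ for the map $\Qp^\times\to T(E)$ given by $\lambda\in X_*(T)$, and $\unr(\phi)$ for the unramified homomorphism sending $p$ to $\phi$. The cyclotomic character $z|z|$ has Hodge--Tate weight $1$. We let $B^-$ be the Borel subgroup opposite to $B$ and $\fb^-$ its Lie algebra. For $\alpha\in\Delta$ we fix the corresponding homomorphism $\SL_2\to G$. We write $u_\alpha(a)$ and $\dot s_\alpha$ for the images of $\left(\begin{smallmatrix}1&a\\0&1\end{smallmatrix}\right)$ and $\left(\begin{smallmatrix}0&1\\-1&0\end{smallmatrix}\right)$, and we normalize coordinates by $u_\alpha(a)_\alpha=a$. Finally $P_\alpha=B\cup B\dot s_\alpha B$, with unipotent radical $N_{P_\alpha}$ and Levi subgroup $L_\alpha\supset T$.

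\section{Twins and leaves}\label{sec:local}

We define good pairs and the two operations from which the fern is built. Everything in this section is local, and $G$ is any split connected reductive group over $E$.

\subsection{Background on \texorpdfstring{$(\varphi,\Gamma)$}{(phi,Gamma)}-modules}\label{sec:prel}

We list the known results that we use, and add one lemma.

\begin{enumerate}[label=(\Alph*)]
\item\label{f:kpx} (\cite[\S\S~2.2, 2.3, 4.4]{KPX14}) The functor $D_\rig$, from families of representations of $\Gal_p$ over $A$ to $(\varphi,\Gamma)$-modules over $\cR_A$, is an exact tensor functor compatible with base change and with cohomology. The cohomology of a $(\varphi,\Gamma)$-module $M$ over $\cR_A$ is computed, compatibly with affinoid base change, by a complex of finite projective $A$-modules in degrees $0,1,2$ of Euler characteristic $-\mathrm{rank}\,M$. Hence, if $H^0$ and $H^2$ vanish at every point, $H^1(M)$ is projective of rank $\mathrm{rank}\,M$ and commutes with base change.

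\item\label{f:rankone} Call a character $\delta$ with values in a field \emph{generic} if $\delta\notin z^\Z\cdot\{1,|z|,|z|^{-1}\}$. Then $H^0$ and $H^2$ of $\cR(\delta)$ vanish (\cite[Prop.~6.2.8]{KPX14}). If $C$ is an Artin local $E$-algebra, every $(\varphi,\Gamma)$-module of rank one over $\cR_C$ is $\cR_C(\delta)$ for a unique $\delta$ (\cite[Prop.~2.3.1]{BC09}).

\item\label{f:berger} (\cite{Ber08}) De Rham $(\varphi,\Gamma)$-modules over $\cR_E$ are potentially semistable, and $D_\cris$ is an exact tensor equivalence between crystalline ones and filtered $\varphi$-modules. On $D_\cris(\cR_E(z^k\unr(a)))$ the Frobenius is $a$ and the filtration jumps at $-k$.

\item\label{f:exp} (\cite[\S~1.4]{Ben11}, \cite[\S~2]{Na14}) If $M$ is crystalline over $\cR_E$ and $p^{-1}$ is not an eigenvalue of $\varphi$ on $D_\cris(M)$, there is an exact sequence, functorial in $M$,
\[0\longrightarrow H^1_f(M)\longrightarrow H^1(M)\xrightarrow{\ \exp^*}\Fil^0D_\cris(M)\longrightarrow0.\]
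If moreover $1$ is not an eigenvalue and all Hodge--Tate weights are $\le0$, counting dimensions shows that $\exp^*$ is an isomorphism $H^1(M)\to D_\cris(M)$.
\end{enumerate}

We call $e\in H^0(M)$ \emph{saturated} if $\cR_A\to M$, $1\mapsto e$ is a split injection of $\cR_A$-modules.

\begin{lem}\label{lem:sat}
Let $M$ be a $(\varphi,\Gamma)$-module over $\cR_A$ and $e\in H^0(M)$.
\begin{enumerate}
\item If $e$ is saturated at every point of $\Sp A$, then $e$ is saturated.
\item If $e$ is saturated at one point, it is saturated over an affinoid neighbourhood of this point.
\end{enumerate}
\end{lem}
\begin{proof}
Let $v$ be the valuation of the variable of the Robba ring. For some small $r>0$, both $M$ and $e$ are defined over $\Sp A\times\{0<v\le r\}$, and the zero locus $Z$ of $e$ satisfies $\varphi^{-1}(Z)=Z\cap\{v\le r/p\}$. So $e$ is saturated after a base change if and only if $Z_0:=Z\cap\{r/p\le v\le r\}$ becomes empty after this base change. This gives (i). In (ii), let $f_1,\dots,f_s$ generate the maximal ideal of the point. On the affinoid $Z_0$ we have $1=\sum f_ig_i$ for some functions $g_i$. Hence $Z_0$ does not meet $\{|f_i|\le\epsilon\ \forall i\}$ for $\epsilon$ small.
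\end{proof}

\subsection{Triangulations and their twins}\label{sec:twin}

We translate nondegeneracy in terms of triangulations and define twins. We refer to \cite{CMQ26} for a systematic study of triangulations with $G$-structure.\bigskip

For a linear algebraic group $H$ over $E$, an \emph{$H$-module} $\cD$ over $\cR_A$ is an exact $E$-linear tensor functor $V\mapsto V(\cD)$ from representations of $H$ to $(\varphi,\Gamma)$-modules over $\cR_A$. We also view it as an $H$-torsor over $\mathrm{Spec}\,\cR_A$ with actions of $\varphi$ and $\Gamma$. A $B$-module $\cB$ has \emph{parameter} $\delta:\Qp^\times\to T(A)$ if $\chi(\cB)\cong\cR_A(\delta_\chi)$ for all $\chi\in X^*(T)$, where $\delta_\chi:=\chi\circ\delta$. Its \emph{weight} is the derivative of $\delta$ at $1$, an element of $\ft\otimes_EA$. A \emph{triangulation} of $\rho:\Gal_p\to G(A)$ is a $(\varphi,\Gamma)$-stable reduction of $D_\rig(\rho)$ to $B$ which has a parameter.

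For $\alpha\in\Delta$ let $W_\alpha$ be the two-dimensional representation of $B$ in which $t\in T$ and $n\in N$ act by $\left(\begin{smallmatrix}\alpha(t)&0\\0&1\end{smallmatrix}\right)$ and $\left(\begin{smallmatrix}1&n_\alpha\\0&1\end{smallmatrix}\right)$. Then $W_\alpha(\cB)$ is an extension of $\cR_A$ by $\cR_A(\delta_\alpha)$. We denote its class, which is well defined up to $A^\times$, by
\[c_\alpha(\cB)\in H^1(\cR_A(\delta_\alpha)).\]
We call a $B$-module over $\cR_E$ \emph{dominant} if its parameter is $z^\lambda\unr(\phi)$ with $(\lambda,\phi)$ as in (\ref{eq:dominant}). Note that the condition on $\phi$ says that $\delta_\alpha$ is generic for all $\alpha\in\Phi$.

\begin{lem}\label{lem:dictionary}
Let $\cB$ be a dominant $B$-module with parameter $z^\lambda\unr(\phi)$. Then all $V(\cB)$ are crystalline, and the functor $V\mapsto D_\cris(V(\cB))$ on representations of $B$ is isomorphic to (\ref{eq:triple}) for some $n\in N(E)$. Moreover $c_\alpha(\cB)\ne0$ if and only if $n_\alpha\ne0$.
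\end{lem}
\begin{proof}
The subspaces $V_{\ge i}:=\bigoplus_{\chi(\lambda)\ge i}V_\chi$ are stable under $B$, and $N$ acts trivially on $V_{\ge i}/V_{\ge i+1}$. So $(V_{\ge i}/V_{\ge i+1})(\cB)$ is crystalline with the single Hodge--Tate weight $i$. Since $H^1(\Gal_p,t^kB^+_{\mathrm{dR}})=0$ for $k>0$, induction on the filtration shows that $V(\cB)$ is de Rham (as in \cite[Prop.~2.3.4]{BC09}). It is thus potentially semistable. Inertia acts on $D_{\mathrm{pst}}$ unipotently and through a finite quotient, hence trivially. The monodromy operators form a derivation of the fibre functor $V\mapsto D_{\mathrm{st}}(V(\cB))$, that is, an element of $D_{\mathrm{st}}(\fb(\cB))$, on which $\varphi$ acts by $p^{-1}$. The eigenvalues of $\varphi$ on this space are $1$ and the $\alpha(\phi)$ for $\alpha\in\Phi^+$. So the monodromy is zero.

As $H^1(E,B)$ is trivial, we can identify $V\mapsto D_\cris(V(\cB))$ with the forgetful functor. The Frobenius becomes an element of $\phi N(E)$. It is $N(E)$-conjugate to $\phi$ because $\alpha(\phi)\ne1$ for all $\alpha$, so we can assume that it is $\phi$. The Hodge filtration induces on $V_{\ge i}/V_{\ge i+1}$ the filtration with the single jump $-i$. Therefore $V=\bigoplus_i(V_{\ge i}\cap\Fil^{-i}V)$, and this grading splits the Hodge filtration. It is functorial and compatible with tensor products, so it comes from a cocharacter of $B$ lifting $\lambda$. Such a cocharacter is $n\lambda n^{-1}$ with $n\in N(E)$, which gives (\ref{eq:triple}).

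Finally, the Frobenius eigenlines in $W_\alpha=E^2$ are the two axes, and $\Fil^0W_\alpha$ is spanned by $(n_\alpha,1)$. So $W_\alpha(\cB)$ splits if and only if $n_\alpha=0$.
\end{proof}

Conversely, by \ref{f:berger}, any $(\lambda,\phi,n)$ satisfying (\ref{eq:dominant}) defines a dominant $B$-module. Hence $r:\Gal_p\to G(E)$ is nondegenerate if and only if it has a dominant triangulation $\cB$ with $c_\alpha(\cB)\ne0$ for all $\alpha\in\Delta$.\bigskip

Let $\cB$ be such a triangulation, given by $(\lambda,\phi,n)$, and let $\alpha\in\Delta$. Write
\begin{equation}\label{eq:n}
n=n_1u_\alpha(n_\alpha),\qquad n_1\in N_{P_\alpha}(E).
\end{equation}
A computation in $\SL_2$ gives $\dot s_\alpha^{-1}n\in n'B^-(E)$, where $n':=(\dot s_\alpha^{-1}n_1\dot s_\alpha)u_\alpha(-1/n_\alpha)\in N(E)$. The group $B^-$ preserves $\Fil_\lambda^\bullet$ on representations of $G$. Thus $\dot s_\alpha$ defines an isomorphism, on representations of $G$, from the functor attached to $(\lambda,s_\alpha(\phi),n')$ to the functor attached to $(\lambda,\phi,n)$.

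\begin{definit}\label{def:twin}
The \emph{$\alpha$-twin} of $\cB$ is the resulting triangulation $\cB'$ of $r$, given by $(\lambda,s_\alpha(\phi),n')$.
\end{definit}

The twin is dominant and $c_\alpha(\cB')\ne0$. In the coordinates (\ref{eq:triple}) attached to $\cB$, it corresponds to the Borel subgroup $\dot s_\alpha B\dot s_\alpha^{-1}$. In particular $\cB'$ is distinct from $\cB$ and induces the same reduction to $P_\alpha$.

\subsection{Good pairs and tangent spaces}\label{sec:tangent}

We describe the subspaces of the tangent space attached to a triangulation in terms of the Hodge filtration. For $\GL_d$, the description of trianguline directions by intersections of Borel subalgebras can be found in \cite{HMS22} and \cite[\S\S~2.4, 2.5]{BD25}.\bigskip

Until the end of \S~\ref{sec:density} we fix a closed polydisc $X$ over $E$ and a continuous homomorphism $\rho:\Gal_p\to G(\cO(X))$. A vector field $\partial$ on $X$ gives the cocycle $g\mapsto(\partial\rho(g))\rho(g)^{-1}$. This defines the map $\ks$, both over $X$ and after any base change.

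\begin{definit}
A \emph{good pair} $(y,\cB)$ consists of a point $y\in X(E)$ and a dominant triangulation $\cB$ of $\rho_y$, such that $c_\alpha(\cB)\ne0$ for all $\alpha\in\Delta$ and $X$ is transverse at $y$.
\end{definit}

Let $\cB$ be any triangulation of $\rho_y$, and $\fa$ a $B$-stable subspace of $\fg$ containing $\fb$. Then $\ks$ induces
\[\kappa_\fa:T_yX\longrightarrow H^1\big((\fg/\fa)(\cB)\big),\qquad\text{and we put}\quad T_\fa(y,\cB):=\ker(\kappa_\fa).\]
Assume that $\cB$ is dominant, given by $(\lambda,\phi,n)$. By \ref{f:rankone} we have $H^0((\fg/\fb)(\cB))=0$, so $\ks$ maps $T_\fb(y,\cB)$ to the subspace $H^1(\fb(\cB))$ of $H^1(\Qp,\fg)$. We obtain a map
\[w:T_\fb(y,\cB)\longrightarrow H^1(\fb(\cB))\longrightarrow H^1(\ft\otimes_E\cR_E)=\Hom_{\mathrm{cont}}(\Qp^\times,\ft)\longrightarrow\ft,\]
where the last arrow is the derivative at $1$. It gives the first order variation of the weight. We also put
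\[\ff:=\Fil^0\fg=\Ad(n)\fb^-,\qquad\theta:=\exp^*\circ\,\ks:T_yX\longrightarrow\ff.\]

\begin{lem}\label{lem:tangent}
Let $\cB$ be a dominant triangulation of $\rho_y$.
\begin{enumerate}
\item We have $T_\fa(y,\cB)=\theta^{-1}(\ff\cap\fa)$.
\item $X$ is transverse at $y$ if and only if $\theta$ is surjective, if and only if $\kappa_\fb$ and $w$ are both surjective.
\end{enumerate}
\end{lem}
\begin{proof}
By (\ref{eq:dominant}), fact \ref{f:exp} applies to $V(\cB)$ for every subquotient $V$ of $\fg$. The Hodge--Tate weights of $(\fg/\fa)(\cB)$ are negative, so $\exp^*$ identifies $\kappa_\fa$ with the composition of $\theta$ and $\ff\to\fg/\fa$. This gives (i). The first equivalence in (ii) is \ref{f:exp} for $\fg$. For the second, we use the exact sequence
\[0\longrightarrow\ff\cap\fb\longrightarrow\ff\longrightarrow\fg/\fb\longrightarrow0,\]
in which $\ff\cap\fb=\Ad(n)\ft$ projects isomorphically to $\ft$. On $H^1(\cR_E)=\Hom_{\mathrm{cont}}(\Qp^\times,E)$, the map $\exp^*$ and the derivative at $1$ have the same kernel, the unramified line. Hence $\theta:T_\fb(y,\cB)\to\ff\cap\fb\cong\ft$ is a non-zero multiple of $w$.
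\end{proof}

\subsection{The leaf through a good pair}\label{sec:leaf}

We construct the families which replace the eigenvariety. Their parametrization by highest weight vectors is the Pl\"ucker description of triangulations used in \cite{CMQ26}, following de Daruvar.\bigskip

For $\lambda\in X_*(T)$ and $m\ge2$ let $\bW_m\subset\ft^{\mathrm{an}}$ be the closed polydisc of centre $\lambda$ and radius $|p|^m$, in the coordinates given by a basis of $X_*(T)$. Put $\Lambda_m:=2(p-1)p^mX_*(T)$.

\begin{prop}\label{prop:leaf}
Let $(y,\cB)$ be a good pair of weight $\lambda$. There are a closed polydisc $\bD=\bW_m\times\bD'$ with centre $o$, a morphism $\pi:\bD\to X$ and a triangulation $\cB_\bD$ of $\pi^*\rho$ with the following properties, where $\delta$ is the parameter of $\cB_\bD$ and $\mu:\bD\to\bW_m$ is the projection.
\begin{enumerate}
\item At $o$ we recover $(y,\cB)$, and $d\pi(T_o\bD)=T_\fb(y,\cB)$.
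\item For $a\in\Zp^\times$ we have $\delta(a)=\lambda(a)\exp\big((\mu-\lambda)\log a\big)$.
\item At every point of $\bD$, the characters $\delta_\alpha$ for $\alpha\in\Phi$ are generic, the classes $c_\alpha$ for $\alpha\in\Delta$ are non-zero, and $\kappa_\fb$ is surjective.
\item The points of $\bD(E)$ at which $\mu$ is a strictly dominant element of $\lambda+\Lambda_m$ give good pairs. They are Zariski dense in $\bD$.
\end{enumerate}
These properties persist when $m$ is increased and $\bD'$ is shrunk around its centre.
\end{prop}

We call such a family a \emph{leaf} through $(y,\cB)$.

\begin{proof}
\textbf{Step 1}: We construct a space of triangulations.\\
Choose a basis $\chi_1,\dots,\chi_r$ of $X^*(T)$ made of strictly dominant characters. Let $V_i$ be the irreducible representation of highest weight $\chi_i$. The map $G/B\to\prod_i\mathbb P(V_i)$ is a closed immersion. Hence highest weight vectors identify $G/N$ with a closed subvariety of $\prod_i(V_i\setminus\{0\})$. It is cut out by a $G$-equivariant polynomial map $\sigma:\prod_iV_i\to Q$, for some representation $Q$ of $G$. Write $\cD=D_\rig(\rho)$. After any base change, a triangulation with parameter $\delta$, together with isomorphisms $\chi_i(\cB)\cong\cR(\delta_{\chi_i})$, is then the same as a tuple of saturated sections
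\[e_i\in H^0\big(V_i(\cD)(\delta_{\chi_i}^{-1})\big)\quad\text{such that}\quad\sigma(e_1,\dots,e_r)=0\ \text{ in }Q(\cD).\]

Let $\widehat T$ be the rigid space of continuous homomorphisms $\Qp^\times\to T$. Over an affinoid of $X\times\widehat T$, the tuples $(e_i)$ without any condition are represented, by \ref{f:kpx}, by the kernel of a map of vector bundles. Choose an $E$-point $o$ of this space corresponding to $(y,\cB)$. By Lemma \ref{lem:sat} the $e_i$ are saturated over an affinoid neighbourhood $\Sp A$ of $o$. Embed $Q(\cD)$ as a direct summand of a free $\cR_A$-module, and let $\cE\subset\Sp A$ be defined by the ideal generated by all Laurent coefficients of the coordinates of $\sigma(e_1,\dots,e_r)$. Near $o$, the space $\cE$ represents the data above.\bigskip

\textbf{Step 2}: We prove that the weight map $\cE\to\ft^{\mathrm{an}}$ is smooth at $o$.\\
Let $C'\to C$ be a surjection of Artin local $E$-algebras with residue field $E$, whose kernel $I$ is killed by the maximal ideal of $C'$. Take a $C$-point $(y_C,\cB_C,(e_i))$ of $\cE$ at $o$ and a lift of its weight to $C'$. As $X$ is smooth, the lifts $y_{C'}$ of $y_C$ form a torsor under $T_yX\otimes I$. Fix one.

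The flag variety is smooth and $\mathrm{Spec}\,\cR_{C'}$ is affine. So the reductions to $B$ of $\cD_{y_{C'}}$ which lift $\cB_C$, stable or not, form a non-empty torsor under $(\fg/\fb)(\cB)\otimes I$. The actions of $\varphi$ and $\Gamma$ on this torsor define a class in $H^1((\fg/\fb)(\cB))\otimes I$, which vanishes exactly when there is a stable lift. Moving $y_{C'}$ by $\tau\in T_yX\otimes I$ twists $\cD_{y_{C'}}$ by $\ks(\tau)$, hence changes this class by $\pm\kappa_\fb(\tau)$. Since $\kappa_\fb$ is surjective (Lemma \ref{lem:tangent}), we can choose $y_{C'}$ so that a stable lift $\cB_{C'}$ exists. By \ref{f:rankone} it has a parameter, which lifts that of $\cB_C$. The $e_i$ lift because the automorphism group of a $(\varphi,\Gamma)$-module of rank one over $\cR_C$ is $C^\times$.

We can still move $y_{C'}$ by $\tau\in T_\fb(y,\cB)\otimes I$ and twist $\cB_{C'}$ by $\ks(\tau)\in H^1(\fb(\cB))\otimes I$. This changes the weight by $w(\tau)$. Since $w$ is surjective, we can reach the prescribed weight. This proves smoothness. For $C'=E[\epsilon]/\epsilon^2$ and $C=E$, the same argument shows that $T_o\cE\to T_yX$ has image $T_\fb(y,\cB)$.\bigskip

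\textbf{Step 3}: We check (i) to (iv).\\
By Step 2 and the inverse function theorem, $o$ has a basis of neighbourhoods $\bD=\bW_m\times\bD'$ in $\cE$ on which the weight is $\mu$. This gives (i). A character of $\Zp^\times$ close to a given one is determined by its derivative, so (ii) holds for $\bD$ small.

The function $|\delta_\alpha(p)|$ is constant near $o$, and only finitely many non-generic characters have this absolute value at $p$. So all $\delta_\alpha$ are generic on $\bD$ if $\bD$ is small. By \ref{f:kpx} and \ref{f:rankone}, each $c_\alpha$ is then a section of a line bundle on $\bD$, and $\kappa_\fb$ is a map from $\pi^*TX$ to a vector bundle. Shrinking $\bD$ gives (iii).

At a point $\xi\in\bD(E)$ with $\mu\in\lambda+\Lambda_m$, (ii) gives $\delta|_{\Zp^\times}=z^\mu$. If $\mu$ is strictly dominant, the triangulation $\cB_\xi$ is dominant by (iii). The map $d\pi$ sends $T_\xi\bD$ to $T_\fb(\pi(\xi),\cB_\xi)$, and $w\circ d\pi=d\mu$ is surjective. So $X$ is transverse at $\pi(\xi)$ by (iii) and Lemma \ref{lem:tangent}, and the pair is good. These points are $p$-adically dense in $(\lambda+\Lambda_m\otimes\Zp)\times\bD'(E)$, hence Zariski dense in $\bD$.
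\end{proof}

\section{Density of crystalline points}\label{sec:main}

We prove that one can pass from a leaf to the leaf of any twin, and deduce the three theorems of the introduction.

\subsection{Good pairs with a good twin}\label{sec:walk}

We show that the extension classes of the twins cannot all vanish along a leaf, by evaluating them outside the dominant chamber.

\begin{prop}\label{prop:walk}
Let $\bD$ be a leaf and $\alpha\in\Delta$. There is a point of $\bD(E)$ which gives a good pair whose $\alpha$-twin is also good.
\end{prop}
\begin{proof}
Transversality does not depend on the triangulation. By the remarks after Definition \ref{def:twin}, we must find a good pair on $\bD$ whose twin $\cB'$ satisfies $c_\beta(\cB')\ne0$ for all $\beta\in\Delta\setminus\{\alpha\}$.\bigskip

\textbf{Step 1}: We interpolate the twins on a slice of $\bD$.\\
Choose $\eta\in\Lambda_m$ with $\alpha(\eta)=0$ and $\beta(\eta)>0$ for all $\beta\in\Delta\setminus\{\alpha\}$. Then choose $\mu_1\in\lambda+\Lambda_m$ such that $k:=\alpha(\mu_1)$ is positive and larger than all the $\beta(\eta)$. The equation $\alpha(\mu)=k$ defines a closed polydisc $\bD_k=\Sp A$ in $\bD$. The points of $\bD_k$ as in (iv) of Proposition \ref{prop:leaf} are Zariski dense in $\bD_k$. Indeed, any $\mu\in\lambda+\Lambda_m$ with $\alpha(\mu)=k$ is the $p$-adic limit of the $\mu+p^j\eta$, and these are strictly dominant for large $j$.

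Let $\cB_k$ be the restriction of $\cB_\bD$ to $\bD_k$, let $\cP$ be the induced $P_\alpha$-module, and put $M:=W_\alpha(\cB_k)$. On $\bD_k$ we have $\delta_\alpha=z^k\unr(a)$ with $a\in A^\times$. Apply Lemma \ref{lem:dictionary} to $\GL_2$ at any point $\xi\in\bD_k$. It shows that $M_\xi$ is crystalline, with weights $k,0$ and distinct Frobenius eigenvalues $a(\xi),1$. Moreover, as $c_\alpha(\xi)\ne0$,
\begin{equation}\label{eq:noncritical}
\text{the line }\Fil^0D_\cris(M_\xi)\text{ is distinct from the two eigenlines.}
\end{equation}
So $M_\xi$ has exactly two stable direct summands of rank one, isomorphic to $\cR(\delta_{\alpha,\xi})$ and $\cR(z^k)$. The space $H^0(M_\xi(z^{-k}))=D_\cris(M_\xi)^{\varphi=1}$ has dimension one, and it is spanned by a saturated section.

Since $A$ is reduced and this dimension is constant, \ref{f:kpx} shows that $H^0(M(z^{-k}))$ is invertible and commutes with base change. It is free because $A$ is a Tate algebra. By Lemma \ref{lem:sat} a generator is saturated. We thus have two stable direct summands
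\[\cL=\cR_A(\delta_\alpha)\subset M,\qquad\cL'\cong\cR_A(z^k)\subset M,\]
with quotients $M/\cL=\cR_A$ and $M/\cL'\cong\cR_A(\delta_\alpha z^{-k})$. There is a $B$-equivariant isomorphism $P_\alpha/B\cong\mathbb P(W_\alpha)$, so stable reductions of $\cP$ to $B$ correspond to stable direct summands of rank one of $M$. The line $\cL$ corresponds to $\cB_k$. At a good pair of $\bD_k$ the line $\cL'$ corresponds to the twin, since this is the only other stable reduction.\bigskip

\textbf{Step 2}: We write $c_\beta(\cB_k)$ and its analogue for the twin as two projections of one class.\\
Let $\beta\in\Delta\setminus\{\alpha\}$ and $q:=-\langle\beta,\alpha^\vee\rangle\ge0$. The abelianization of $N_{P_\alpha}$ has a quotient $V_\beta$ which is an irreducible representation of $L_\alpha$ with weights $\beta,\beta+\alpha,\dots,\beta+q\alpha$. We have
\begin{equation}\label{eq:sym}
V_\beta\cong\beta\otimes\Sym^qW_\alpha,
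\end{equation}
equivariantly for $B$ and for $\SL_2$. If a Borel subgroup of $P_\alpha$ corresponds to the line $\ell\subset W_\alpha$, then the coinvariants of its unipotent radical on $V_\beta$ are $\beta\otimes(W_\alpha/\ell)^{\otimes q}$.

The quotient $V_\beta\rtimes L_\alpha$ of $P_\alpha$ acts on $V_\beta$ by affine maps. This gives an extension of the trivial representation of $P_\alpha$ by $V_\beta$. Its restriction to $B$, pushed out along $V_\beta\to\beta$, is isomorphic to $W_\beta$. Applying $\cP$ to this extension we get a class
\[C_\beta\in H^1(V_\beta(\cP)),\qquad V_\beta(\cP)\cong\cR_A(\delta_\beta)\otimes\Sym^qM.\]
The quotients $M/\cL$ and $M/\cL'$ give two surjections
\[V_\beta(\cP)\longrightarrow\cR_A(\delta_\beta),\qquad V_\beta(\cP)\longrightarrow\cR_A(\delta'_\beta),\quad\text{where }\delta'_\beta:=\delta_{\beta+q\alpha}z^{-qk}.\]
The first one sends $C_\beta$ to $c_\beta:=c_\beta(\cB_k)$. Let $c'_\beta$ be the image of $C_\beta$ under the second. At a good pair of $\bD_k$ with twin $\cB'$, the class $c'_\beta$ specializes to $c_\beta(\cB')$, by the same description applied to $\cB'$. Since $\beta+q\alpha$ is a root, $\delta'_\beta$ is generic at every point. So $c'_\beta$ is a section of a line bundle on $\bD_k$ whose formation commutes with base change.\bigskip

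\textbf{Step 3}: We prove that the section $c'_\beta$ is non-zero.\\
Since $0<\beta(\eta)<k$, there is $\mu\in\mu_1+\Z\eta$ with
\[-k<\beta(\mu)\le0.\]
Let $\xi\in\bD_k(E)$ be a point of weight $\mu$. The module $V_\beta(\cP)_\xi$ is crystalline, with Hodge--Tate weights $\beta(\mu)+ik$ for $0\le i\le q$. Only the first of these is $\le0$. Hence
\[\Fil^0D_\cris(V_\beta(\cP)_\xi)=D_\cris(\cR_E(\delta_{\beta,\xi}))\otimes\big(\Fil^0D_\cris(M_\xi)\big)^{\otimes q}.\]
By (\ref{eq:noncritical}) this line maps isomorphically both to $D_\cris(\cR_E(\delta_{\beta,\xi}))$ and to $D_\cris(\cR_E(\delta'_{\beta,\xi}))$. The characters $\delta_{\beta+i\alpha}$ are generic, so neither $1$ nor $p^{-1}$ is a Frobenius eigenvalue of $V_\beta(\cP)_\xi$. Both quotients have weight $\beta(\mu)\le0$, so $\exp^*$ is an isomorphism for each of them by \ref{f:exp}. The functoriality of $\exp^*$ now gives
\[c_\beta(\xi)\ne0\iff\exp^*(C_\beta(\xi))\ne0\iff c'_\beta(\xi)\ne0.\]
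But $c_\beta(\xi)\ne0$ by (iii) of Proposition \ref{prop:leaf}.\bigskip

As $\bD_k$ is irreducible, the locus where all the $c'_\beta$ are non-zero is Zariski open and non-empty. It contains a good pair by Step 1.
\end{proof}

\subsection{The local density theorem}\label{sec:density}

We prove Theorem \ref{thm:localintro} by induction on the height of roots. Let $\cS\subset X(E)$ be the set of points which belong to a good pair, that is, the set of nondegenerate points at which $X$ is transverse.

\begin{prop}\label{prop:df}
If $f\in\cO(X)$ vanishes on $\cS$, then $df_y=0$ for all $y\in\cS$.
\end{prop}
\begin{proof}
For $h\ge0$ let $\fa_h$ be the sum of $\fb$ and of the root spaces $\fg_{-\gamma}$ for $\gamma\in\Phi^+$ of height $\le h$. It is stable under $B$, and it equals $\fg$ for large $h$. We prove by induction on $h$:
\begin{equation}\label{eq:induction}
df_y\text{ vanishes on }T_{\fa_h}(y,\cB)\text{ for \emph{every} good pair }(y,\cB).
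\end{equation}
On a leaf we have $f\circ\pi=0$ by (iv) of Proposition \ref{prop:leaf}. With (i) of that proposition this gives the case $h=0$.

Let $h\ge1$ and assume (\ref{eq:induction}) for $h-1$. For $\gamma\in\Phi^+$ of height $h$, the subspace $\fa^\gamma:=\fa_{h-1}\oplus\fg_{-\gamma}$ is stable under $B$. For any $B$-stable $\fa$ we have $\ff\cap\fa=\Ad(n)(\fb^-\cap\fa)$. Thus $\ff\cap\fa_h=\sum_\gamma\ff\cap\fa^\gamma$, and Lemma \ref{lem:tangent} shows that $T_{\fa_h}(y,\cB)$ is the sum of the $T_{\fa^\gamma}(y,\cB)$. If (\ref{eq:induction}) fails for $h$, there are therefore a root $\gamma$ of height $h$ and a good pair such that
\begin{equation}\label{eq:absurd}
df_y\text{ does not vanish on }T_{\fa^\gamma}(y,\cB).
\end{equation}
Choose $\alpha\in\Delta$ with $\langle\gamma,\alpha^\vee\rangle>0$. If $h=1$ then $\gamma=\alpha$. If $h\ge2$ then $s_\alpha(\gamma)$ is a positive root of height $<h$.\bigskip

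\textbf{Step 1}: We reduce to the case where the $\alpha$-twin is good.\\
Take a leaf $\bD$ through $(y,\cB)$. Over $\bD$ the map $\kappa_{\fa^\gamma}$ is a surjection of vector bundles, because $\kappa_\fb$ is one and $H^2((\fa^\gamma/\fb)(\cB_\bD))=0$. So the spaces $T_{\fa^\gamma}$ form a subbundle of $\pi^*TX$. After shrinking $\bD$, the form $df$ is non-zero on every fibre of this subbundle. By Proposition \ref{prop:walk} we can replace $(y,\cB)$ by a good pair which satisfies (\ref{eq:absurd}) and whose $\alpha$-twin $(y,\cB')$ is good.\bigskip

\textbf{Step 2}: We apply the induction hypothesis to $\cB$ and $\cB'$.\\
We use the coordinates (\ref{eq:triple}) attached to $\cB$, and put $\fa'_{h-1}:=\Ad(\dot s_\alpha)\fa_{h-1}$. By Lemma \ref{lem:tangent} for $\cB$ and for $\cB'$, the induction hypothesis says that $df_y$ vanishes on $\theta^{-1}(\ff\cap\fa_{h-1})$ and on $\theta^{-1}(\ff\cap\fa'_{h-1})$. The map $\theta$ is surjective, and $\ff\cap\fa_{h-1}$ has codimension one in $\ff\cap\fa^\gamma$. To contradict (\ref{eq:absurd}) it is thus enough to find
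\[v\in\ff\cap\fa^\gamma\cap\fa'_{h-1}\quad\text{with}\quad v\notin\fa_{h-1}.\]
The spaces $\fa^\gamma$, $\fa_{h-1}$ and $\fa'_{h-1}$ are stable under $N_{P_\alpha}$. By (\ref{eq:n}) we can therefore replace $\ff$ by $\Ad(u_\alpha(n_\alpha))\fb^-$.

If $h\ge2$, take $0\ne v\in\fg_{-\gamma}$. It lies in the nilpotent radical of the parabolic subalgebra opposite to $\mathrm{Lie}\,P_\alpha$. This radical is contained in $\fb^-$ and is stable under $u_\alpha(n_\alpha)$, so $v\in\Ad(u_\alpha(n_\alpha))\fb^-$. Also $v\in\fa'_{h-1}$ because $\fg_{-s_\alpha(\gamma)}\subset\fa_{h-1}$.

If $h=1$, take for $v$ the image of $\left(\begin{smallmatrix}1&0\\2/n_\alpha&-1\end{smallmatrix}\right)\in\mathfrak{sl}_2$. This matrix fixes the vector $(n_\alpha,1)$, so $v\in\Ad(u_\alpha(n_\alpha))\fb^-$. Moreover $v$ lies in $\ft\oplus\fg_{-\alpha}\subset\fa^\gamma\cap\fa'_0$, and not in $\fa_0=\fb$.
\end{proof}

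\begin{thm}\label{thm:local}
If $\cS$ is not empty, it is Zariski dense in $X$.
\end{thm}
\begin{proof}
By Proposition \ref{prop:df}, the ideal of functions vanishing on $\cS$ is stable under the partial derivatives of the Tate algebra $\cO(X)$. So an element of this ideal has zero Taylor series at any point of $\cS$, and hence is zero.
\end{proof}

\subsection{Global deformation spaces}\label{sec:global}

We prove Theorem \ref{thm:globalintro}, with the notation of the introduction. The point is that the vanishing of the adjoint Selmer group gives transversality, by an Euler characteristic count of the kind used in \cite{Ch11} and \cite{HS22}.

\begin{thm}\label{thm:global}
Assume that $p$ splits completely in $F$, and let $x\in\fX(E)$ satisfy (i), (ii) and (iii) of Theorem \ref{thm:globalintro}. Then $\fX$ is smooth at $x$ of dimension $\dim G+[F:\Q]\dim B$. The points of $\fX(E)$ which are nondegenerate at all $v\mid p$ are Zariski dense in arbitrarily small affinoid neighbourhoods of $x$, and in the irreducible component of $\fX$ through $x$.
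\end{thm}
\begin{proof}
Put $d:=[F:\Q]$ and $h^i:=\dim_EH^i(\Gal_{F,S},\fg)$. Let $v\in S$ be finite and prime to $p$. As $H^2(F_v,\fg)=0$, the local Euler characteristic formula shows that all classes in $H^1(F_v,\fg)$ are unramified. Hence the kernel of
\begin{equation}\label{eq:loc}
H^1(\Gal_{F,S},\fg)\longrightarrow\bigoplus_{v\mid p}H^1(F_v,\fg)/H^1_f(F_v,\fg)
\end{equation}
is $H^1_f(F,\fg)=0$. By \ref{f:exp} the target has dimension $d\dim B$. On the other hand, oddness and the global Euler characteristic formula give
\[h^1=h^0+h^2+d(\dim G-\dim N)=h^0+h^2+d\dim B.\]
So $h^0=h^2=0$ and (\ref{eq:loc}) is bijective.

The completed local ring of $\fX$ at $x$ pro-represents the lifts of $\rho_x$ to Artin local $E$-algebras (\cite[Prop.~2.3.5]{Ki09}, whose proof applies to any $\cG$). As $h^2=0$ it is formally smooth. Its tangent space is the space of cocycles, of dimension $\dim G+h^1$. In particular $x$ has a basis of neighbourhoods $X$ which are closed polydiscs.

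Since $G$ is open in $\cG$, the universal lift sends the decomposition groups above $p$ to $G$. Its restrictions to these groups form a homomorphism $\Gal_p\to G^d(\cO(X))$. For the group $G^d$ the point $x$ is nondegenerate, and $X$ is transverse at $x$ by (\ref{eq:loc}). Theorem \ref{thm:local} gives the density in $X$. Finally, a Zariski closed subset of $\fX$ which contains $X$ contains the irreducible component through $x$ (\cite[Lemma 2.2.3]{Con99}).
\end{proof}

\subsection{Representations unramified outside \texorpdfstring{$p$}{p}}\label{sec:levelone}

We prove Theorem \ref{thm:leveloneintro}. Modular forms are used only to provide the starting point $x$.\bigskip

We need the following consequence of known results. Let $r_f$ be the $p$-adic representation attached to a cuspidal eigenform $f$ of level one, and put $U_j:=\Sym^{2j}r_f\otimes(\det r_f)^{-j}$. Then
\begin{equation}\label{eq:NT}
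H^1_f(\Q,U_j)=0\quad\text{for all odd }j\ge1.
\end{equation}
Indeed, all symmetric powers of $f$ are cuspidal automorphic by \cite{NT21}. So, for an imaginary quadratic field $K$, the restriction of $U_j$ to $K$ comes from a regular algebraic, conjugate self-dual, cuspidal automorphic representation. It is irreducible over $K(\mu_{p^\infty})$, since $f$ has no complex multiplication. Under these hypotheses the adjoint Bloch--Kato Selmer group over $\Q$ vanishes (\cite{Th22}, which extends \cite{NT23}). The adjoint representation contains $\bigwedge^2U_j=U_1\oplus U_3\oplus\dots\oplus U_{2j-1}$ as a direct summand, whence (\ref{eq:NT}).

\begin{thm}\label{thm:levelone}
Let $\cG=G$ be split adjoint with $-1$ in its Weyl group, and let $p$ be any prime. For a suitable $E$ there is $\rho_x:\Gal_{\Q,\{p,\infty\}}\to G(\cO)$ satisfying (i), (ii) and (iii) of Theorem \ref{thm:globalintro}. Consequently the deformation space of its reduction has an irreducible component of dimension $\dim G+\dim B$ in which the crystalline points are Zariski dense.
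\end{thm}
\begin{proof}
The cusp form of level one and weight $12$ has a $p$-stabilization of slope $s>0$. The cuspidal eigencurve of tame level one (\cite{CM98}, \cite{Bu07}) then contains points of slope $s$ and of arbitrarily large integer weight $k$. For $k>2s+2$ such a point is classical by \cite{Col96}, and it is old at $p$ since $s\ne(k-2)/2$. We get an eigenform $f$ of level one whose crystalline Frobenius eigenvalues have valuations $s$ and $k-1-s$, up to the usual twist. By weak admissibility $r_f|_{\Gal_p}$ is not split. The ratio $a$ of the two eigenvalues has non-zero valuation, and has complex absolute value $1$ by Deligne's theorem. So $a^j\notin\{1,p\}$ for all $j\in\Z\setminus\{0\}$. For $E$ large enough, $r_f|_{\Gal_p}$ is therefore nondegenerate.

Let $\iota:\PGL_2\to G$ be a principal homomorphism over $E$ sending the diagonal torus to $T$ and the upper triangular matrices to $B$. Put $\rho_x:=\iota\circ r_f$. The image under $\iota$ of a non-trivial unipotent element is regular unipotent, so all its coordinates $n_\alpha$ are non-zero. If $(\lambda,\phi,n)$ is the triple of $\rho_x|_{\Gal_p}$ and $\alpha$ is a root of height $j$, then $\alpha(\lambda)=j(k-1)$ and $\alpha(\phi)=a^{\pm j}$. This gives (iii).

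By \cite{Ko59} we have $\fg=\bigoplus_iU_{j_i}$, where the $j_i$ are the exponents of $G$. They are odd because $-1$ lies in the Weyl group, and their sum is $\dim N$. For odd $j$ the invariants of complex conjugation in $U_j$ have dimension $j$. This gives (i), and (\ref{eq:NT}) gives (ii). Finally, after enlarging $E$ and conjugating, $\rho_x$ has values in $G(\cO)$ (\cite[Thm.~4.8]{BHKT19}). We conclude by Theorem \ref{thm:global}.
\end{proof}

\end{document}
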